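\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\pf}{\noindent {\bf Proof.} }
\newcommand{\claim}[1]{\medskip\textit{Claim #1.}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\def\qed{\hfill \rule{4pt}{7pt}}

\begin{document}

\title{Almost parallel classes in Steiner triple systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An almost parallel class in a Steiner triple system is a matching that misses exactly one point. We show that, for sufficiently large $n\equiv 1\pmod 6$, a Steiner triple system of order $n$ with no almost parallel class exists if and only if $n=2^s-1$ or $n=2\cdot 3^s+1$ for some $s$. This disproves a conjecture of Rosa and Colbourn. For all other large $n\equiv 1\pmod 6$, it improves Montgomery's bound $(n-4)/3$ on the matching number to the best possible value $(n-1)/3$.
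\end{abstract}

\section{Introduction}

A {\it Steiner triple system} of {\it order} $n$ consists of a set $V$ of $n$ {\it points} and a family of 3-subsets of $V$, called {\it triples}, such that any two points lie in exactly one triple. Such a system exists precisely when $n\equiv 1$ or $3\pmod 6$. A {\it matching} $M$ is a set of disjoint triples, and $V(M)$ denotes their union. A set of the form $V(M)$ is {\it matchable}. A matching is a {\it parallel class} if it covers every point, and an {\it almost parallel class} if it misses exactly one point.

Brouwer \cite{Br81} showed that every Steiner triple system of order $n$ has a matching missing $O(n^{2/3})$ points. Alon, Kim, and Spencer \cite{AKS97} reduced this to $O(n^{1/2}\log^{3/2}n)$, and Keevash, Pokrovskiy, Sudakov, and Yepremyan \cite{KPSY22} reduced it to $O(\log n/\log\log n)$. Montgomery \cite{Mo23} then proved, for large $n$, Brouwer's conjecture that there is always a matching with at least $(n-4)/3$ triples. Thus, for large $n\equiv 1\pmod 6$, a maximum matching misses either one point or four. Rosa and Colbourn expected the second possibility to occur for essentially every order (see also \cite{BH13}).

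\begin{conj}[Rosa and Colbourn \cite{RC92}]\label{conj}
For every $n\equiv 1\pmod 6$ with $n>13$, some Steiner triple system of order $n$ has no almost parallel class.
\end{conj}

Two infinite families of such systems are known. The first is the projective system, whose points are the nonzero vectors of $\mathbb Z_2^s$ and whose triples are the 3-sets with sum zero. Its order $2^s-1$ is $1\pmod 6$ for odd $s$. The points sum to zero, so the point missed by an almost parallel class would be the zero vector.

The second family, of order $2\cdot 3^s+1$, is due to Bryant and Horsley \cite{BH13}. Its point set is $(\mathbb Z_2\times\mathbb Z_3^s)\cup\{\infty\}$. Its triples are the zero-sum 3-subsets of the group and the sets $\{\infty,(0,t),(1,t)\}$. The group elements sum to $(1,0)$, so an almost parallel class cannot miss $\infty$. If it contains $\{\infty,(0,t),(1,t)\}$, then summing shows that the missed point is $(0,t)$, which is already covered.

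We prove that these two families account for all large orders.

\begin{theorem}\label{main}
Let $n\equiv 1\pmod 6$ be sufficiently large. There is a Steiner triple system of order $n$ with no almost parallel class if, and only if, for some integer $s$,
\begin{itemize}
\item[$(i)$] $n=2^s-1$, or
\item[$(ii)$] $n=2\cdot 3^s+1$.
\end{itemize}
\end{theorem}

So Conjecture~\ref{conj} holds for only $O(\log x)$ orders up to $x$. Together with \cite{Mo23}, the theorem determines the least matching number of a Steiner triple system of each large order $n\equiv 1\pmod 6$. It is $(n-4)/3$ in cases $(i)$ and $(ii)$, and $(n-1)/3$ otherwise.

\medskip

{\bf Remark}. Rosa and Colbourn made a companion conjecture on systems of order $3\pmod 6$ with no parallel class; see \cite{BH15}. We do not settle that conjecture.

\medskip

The plan of the proof comes from work of Lu, Wang, and Yu \cite{LWY17} on $k$-partite $k$-graphs of large co-degree. There, an absorber completes a near-perfect matching, a shortage of absorbers forces a parity structure, and the hypergraphs with that structure are examined separately. Here every co-degree is one, and parity is replaced by an abelian group of order nearly $n$.

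To define this group, identify points and sets of points with their indicator vectors. For $U\subseteq V$, let $\mathbb Z_0^U$ be the group of integer vectors supported on $U$ with coordinate sum zero. Let $\Lambda(U)$ be the subgroup generated by the vectors $e-e'$, where $e,e'$ are triples in $U$, and put
$$G(U):=\mathbb Z_0^U/\Lambda(U).$$
Fix $o\in U$, and call the image $\phi(x)$ of $x-o$ the {\it label} of $x\in U$. Write $\phi(X):=\sum_{x\in X}\phi(x)$. Then $\phi(e)$ takes the same value $c$ for all triples $e$ in $U$. A {\it fibre} is a set $\phi^{-1}(g)$. We say that the system is {\it close to an abelian group} if $|G(V\setminus W)|\ge n^{0.99}$ for some $W$ with $|W|\le n^{0.01}$.

In Section 2, we prove an absorbing lemma. The absorbing method is due to R\"odl, Ruci\'nski, and Szemer\'edi \cite{RRS09}. From Montgomery we take distributive absorption \cite{Mo19}, and the idea of shrinking the uncovered set by spending interchangeable pairs found through expansion \cite{Mo23}. In Section 3, we relate $G(U)$ to the possibility of exchanging one uncovered point for another. Lattices such as $\Lambda(U)$ were used for dense hypergraphs in \cite{Han17,KM15}. Section 4 treats systems close to an abelian group; its first claim is in the spirit of the zero-sum absorption of M\"uyesser and Pokrovskiy \cite{MP25}. Section 5 treats the remaining systems.

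Throughout, we fix a Steiner triple system on $V$ of sufficiently large order $n\equiv 1\pmod 6$. Let $x*y$ be the third point of the triple through $x$ and $y$, and let $x*x:=x$. For each $x$, the map $y\mapsto x*y$ is an involution of $V$. Set $\delta:=10^{-4}$ and $\beta:=10^{-9}$. A set is {\it small} if it has $O(n^{1-\beta/2})$ points. All implied constants are absolute. A random point is {\it uniform} if it is uniformly distributed on $V$.

\section{An absorbing lemma}

We need two known results. The first is due to Sinclair and Jerrum \cite{SJ89}.

\begin{lemma}\label{mix}
Consider a finite reversible Markov chain with stationary distribution $\pi$, holding probabilities at least $1/2$, and conductance $\Phi>0$. Its $\tau$-step transition probabilities satisfy $|p^{(\tau)}_{ij}/\pi_j-1|\le (1-\Phi^2/2)^\tau/\min_l\pi_l$.
\end{lemma}

The second is a special case of a theorem of Ehard, Glock, and Joos \cite[Theorem 1.2]{EGJ20}.

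\begin{lemma}\label{nibble}
Let $\eta:=\delta/450$ and let $\Delta$ be sufficiently large. Let $H$ be a 3-graph with maximum degree at most $\Delta$, maximum co-degree at most $\Delta^{1-\delta}$, and at most $\exp(\Delta^{\eta^2})$ edges. Given at most $\exp(\Delta^{\eta^2})$ sets $F\subseteq E(H)$, each of size at least $\Delta^{1+\delta}$, there is a matching $M$ with $|M\cap F|=(1\pm\Delta^{-\eta})|F|/\Delta$ for each of them.
\end{lemma}

We first find a large supply of interchangeable pairs. The choice of an expanding subgraph below follows \cite{To24}, and the use of a random walk to find a path without repeated points is similar to \cite{JMY23}.

\begin{lemma}\label{pairs}
There are a set $P$ of ordered pairs of distinct points and a permutation $\mu$ of $V$ with the following properties.
\begin{itemize}
\item[$(i)$] $(y,\mu(y))\in P$ for all but $o(n)$ points $y$.
\item[$(ii)$] Let $Y$ be small and let $p_1,\ldots,p_d\in P$ be disjoint, where $1\le d\le\log^3n$. Then there is a set $C$ of $O(d\log^6n)$ points, disjoint from $Y$ and from every $p_i$, such that each $C\cup p_i$ is matchable.
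\end{itemize}
\end{lemma}

\pf Define a directed multigraph on $V^2$. Each $(q_1,q_2,q_3,q_4)\in V^4$, called a {\it grid}, is an edge from $(q_1*q_2,q_3*q_4)$ to $(q_1*q_3,q_2*q_4)$. Exchanging $q_2$ and $q_3$ reverses the edge. A grid together with either of its ends is matchable, provided that the six points are distinct.

Every vertex has $n^2$ outgoing edges, one for each choice of $q_1$ and $q_3$. We say that such an edge {\it introduces} the points $q_1,q_2,q_3,q_4,q_1*q_3,q_2*q_4$. For a random outgoing edge, each of these points is uniform, and any two of them, other than the last two, coincide with probability $1/n$.

Let $e(P)$ denote the number of edges inside $P$, and let $\gamma:=\log^{-2}n$. Choose a nonempty set $P$ of pairs of distinct points maximizing $e(P)/|P|^{1+\gamma}$. The set of all such pairs spans at least $n^4-2n^3$ edges, so
\begin{equation}\label{dense}
e(P)\ge (1-o(1))n^2|P|.
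\end{equation}
Hence there are $(x,y)\in P$ and $q_1$ for which all but $o(n)$ choices of $q_3$ give an edge inside $P$. The permutation defined by $\mu(q_1*q_3):=(x*q_1)*(y*q_3)$ satisfies $(i)$.

If $P'\subseteq P$ and $|P'|=\alpha|P|$, then $e(P')\le\alpha^{1+\gamma}e(P)$. In particular, deleting one vertex destroys at least $e(P)/|P|$ edges, so every out-degree within $P$ is at least $n^2/3$. Also, if $\alpha\le 1/2$, then the number of edges from $P'$ to $P\setminus P'$ is at least
$$\tfrac12(\alpha-\alpha^{1+\gamma})e(P)\ge \gamma n^2|P'|/5.$$
Thus the lazy random walk on $P$ has conductance at least $\gamma/10$. Let $\pi$ be its stationary distribution and let $\tau:=\lceil\log^6n\rceil$. By Lemma~\ref{mix}, a walk of length at least $\tau$ from any vertex ends at any given $p$ with probability $(1+o(1))\pi(p)$.

\claim{1} Statement $(ii)$ holds for $d\le 2$.

By $(i)$, we may assume $d=2$. Run the walk from $p_1$ for $3\tau$ steps, conditioned to end at $p_2$. Consider three portions of it:
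\begin{itemize}
\item the first $2\tau$ steps;
\item the last $2\tau$ steps, read backwards;
\item the first $\tau$ steps together with the last $\tau$ steps read backwards.
\end{itemize}
By mixing and reversibility, the law of each portion is within a factor $1+o(1)$ of the corresponding law for independent unconditioned walks from $p_1$ and $p_2$. In a step of an unconditioned walk, given the past, each point introduced equals a specified point with probability at most $3/n$, and two of them coincide with probability $O(1/n)$. So, with probability $1-o(1)$, the points introduced within each portion are distinct and avoid $Y\cup p_1\cup p_2$.

Any two of the grids and intermediate pairs of the walk are introduced in a common portion, so they are disjoint. Let $C$ be their union. Matching each grid with the pair before it covers $C\cup p_1$, and matching each grid with the pair after it covers $C\cup p_2$. $\Box$

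\medskip

Now choose a uniformly random $p\in P$ and a random grid $Q=(q_1,\ldots,q_4)$ among the $n^2$ leaving it. Put $p':=(q_1*q_3,q_2*q_4)$ and $p'':=(q_1*q_4,q_2*q_3)$. Each is the end of a random edge leaving $p$, so by (\ref{dense}) both lie in $P$ with probability $1-o(1)$. They meet only if $q_1=q_2$ or $q_3=q_4$. For any set $Y'$, at most $2|Y'|n|P|$ edges from $P$ end in a pair meeting $Y'$, so $p$ meets $Y'$ with probability at most $6|Y'|/n$. Hence we can choose $Q$ and $p,p',p''\in P$ on ten distinct points outside any given small set. The union of $Q$ with any one of the three pairs is matchable.

For $d\ge 3$, take such $Q,p,p',p''$. By induction, choose disjoint sets on new points as in $(ii)$ for the three lists $(p_1,\ldots,p_{d-2},p)$, $(p_{d-1},p')$, and $(p_d,p'')$. Let $C$ be their union with $Q\cup p\cup p'\cup p''$. To cover $C\cup p_i$, match $p_i$ with its own set, match the other two sets with their new pairs, and match $Q$ with the remaining new pair. \qed

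\medskip

We fix $P$ and $\mu$ from now on.

\begin{lemma}\label{template}
Let $\sigma$ be a set of $m$ disjoint pairs from $P$, where $\sqrt n\le m=O(n^{1-\beta})$, and let $0\le m'\le m$. Let $Y$ be a small set disjoint from their union $V(\sigma)$. Then there is a small set $A\supseteq V(\sigma)$, disjoint from $Y$, such that deleting any $m'$ pairs of $\sigma$ from $A$ leaves a matchable set.
\end{lemma}

\pf Using Lemma~\ref{pairs}$(i)$, choose a set $\sigma^+$ of $4m$ further disjoint pairs from $P$ avoiding $Y$. Let $I$ be an index set of size $5m-m'$. Join each element of $I$ to each pair in $\sigma\cup\sigma^+$ independently with probability $(\log^2n)/m$.

Suppose that deleting some $m'$ pairs of $\sigma$ leaves a bipartite graph with no perfect matching. By Hall's theorem, its two sides contain nonempty sets of total size $|I|+1$ with no edge between them. Let $j$ be the size of the smaller set. After the members of $\sigma$ are discarded, the larger set has size at least $m$, and it is obtained from $I$ or from $\sigma^+$ by deleting fewer than $j$ elements. So the probability of this event is at most $\sum_{j\ge1}2(5m+1)^{2j}e^{-j\log^2n}=o(1)$.

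Fix an outcome in which this event fails and all degrees are at most $\log^3n$. For each $i\in I$ in turn, apply Lemma~\ref{pairs}$(ii)$ to the neighbours of $i$, avoiding $Y$ and all points used so far. Let $A$ be the union of the resulting sets and all $5m$ pairs. \qed

\medskip

Next we describe how pairs are spent. Call a point $u$ {\it bad} if $u\in\{y*\mu(y),\,y*\mu^2(y)\}$ for at least $n/1000$ points $y$, and {\it good} otherwise. There are at most $2000$ bad points.

Let $j\in\{3,4\}$ and let $u_1,\ldots,u_j$ be distinct good points. A {\it round} on $(u_1,\ldots,u_j)$ is obtained by choosing independent uniform points $y_1,\ldots,y_j$ and setting
$$y_i':=u_i*y_i,\qquad v_i:=\mu(y_i')*\mu(y_{i+1}),\qquad t_i:=\mu(v_i),$$
with subscripts modulo $j$. The points $y_i,y_i',v_i$ are the {\it keys}, and each key $k$ has the pair $(k,\mu(k))$. The round is {\it proper} if these pairs belong to $P$, are disjoint, and avoid $u_1,\ldots,u_j$. In that case the triples $\{u_i,y_i,y_i'\}$ and $\{\mu(y_i'),\mu(y_{i+1}),v_i\}$ form a matching. It covers $u_1,\ldots,u_j$ and all points of the $3j$ pairs except $t_1,\ldots,t_j$.

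Each key is a function of one or two of the variables $y_i$, and it is bijective in each of them. Two keys depend on different sets of variables unless they are $y_i$ and $y_i'$. So, with this exception, any two keys are independent and uniform. Since $u_i$ is good, the pairs of $y_i$ and $y_i'$ meet with probability at most $2/1000+1/n$. Hence a round is proper with probability at least $0.99$.

An {\it extended round} has one more key $v_0:=t_1*t_2$ and one more triple $\{t_1,t_2,v_0\}$. It leaves $t_0:=\mu(v_0)$ uncovered in place of $t_1$ and $t_2$. The key $v_0$ is bijective in $y_1$ and in $y_3$. So it is independent of each other key, except for $v_3$ when $j=3$. In particular, an extended round with $j=4$ is proper with probability at least $0.99$.

We will colour the points independently at random, using at most twelve colours. Each colour has probability $n^{-\beta}$, and the remaining points stay uncoloured. A {\it red-blue pair} is a pair $(k,\mu(k))\in P$ with $k$ red and $\mu(k)$ blue. The red-blue pairs are disjoint. With probability $1-o(1)$, each colour is used at most $2n^{1-\beta}$ times, and we always choose an outcome in which this holds.

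\begin{lemma}\label{colour}
Consider a random sequence of at most $26$ points, each of which is uniform. Suppose that, with probability at least $1/2$, its entries are distinct and it has a certain property. Prescribe a colour for each position. Then, with probability at least $1-e^{-\sqrt n}$ over the colouring, there are $n^{1-27\beta}$ disjoint outcomes with that property and the prescribed colours.
\end{lemma}

\pf The sequence meets a given set of $26n/10^4$ points with probability less than $1/2$. So we can greedily find $n/10^4$ disjoint outcomes with distinct entries and the property. They are correctly coloured independently, each with probability at least $n^{-26\beta}$. The assertion follows from Chernoff's bound. \qed

\medskip

A {\it state} is a sequence of three distinct good points. We can now prove the absorbing lemma.

\begin{lemma}\label{absorb}
Let $\sigma$ be a set of disjoint pairs from $P$. Let $Z$, $R$, and $V(\sigma)$ be disjoint sets of size $O(n^{1-\beta})$, with $n-|Z|\equiv 2\pmod 3$. For each state $u$, let $F_u$ be either empty or a set of at least $n^{1+\delta}$ triples in $R$. Then there is a state $u$, disjoint from $Z\cup V(\sigma)$, such that deleting $Z$, $u$, and any ten pairs of $\sigma$ from $V$ leaves a matchable set. If $F_u\ne\emptyset$, then all these matchings can be chosen to contain one fixed triple of $F_u$.
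\end{lemma}

\pf Cover the bad points outside $Z\cup V(\sigma)$ by a matching $M_0$ of bounded size that avoids $Z\cup V(\sigma)$. Set aside a set $L_0$ of four further good points. Let $Y:=Z\cup R\cup V(M_0)\cup L_0$.

Colour at random, and let $\sigma_0$ consist of the red-blue pairs that avoid $Y\cup V(\sigma)$. All their points are good. We use three kinds of moves: rounds with $j=3$, rounds with $j=4$, and extended rounds with $j=4$. They spend $9$, $12$, and $13$ pairs, respectively. By Lemma~\ref{colour} and a union bound, we may assume that each kind of move, on each sequence of distinct good points, has $n^{1-27\beta}$ disjoint proper outcomes whose pairs lie in $\sigma_0$.

Let $m':=\lceil n^{1-\delta/500}\rceil<n^{1-27\beta}$. Let $A$ be given by Lemma~\ref{template} for $\sigma\cup\sigma_0$, $m'$, and $Y$. Put $U:=V\setminus(Z\cup A\cup V(M_0)\cup L_0)$.

\claim{1} Some matching $M_1$ in $U$ misses $O(n^{1-\delta/450})$ points of $U$ and contains a triple from every nonempty $F_u$.

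For $\xi\in\mathbb R^U$, let $\bar\xi$ be its mean, and define
$$D\xi(x):=\sum_{e:\ x\in e\subseteq U}\ \sum_{y\in e}\xi(y),\qquad D_0\xi(x):=\frac n2\,\xi(x)+n\bar\xi,$$
where $e$ ranges over triples. As $V\setminus U$ is small, $\|D-D_0\|=o(n)$ in the $\ell_\infty$ operator norm. Also, $D_0^{-1}\xi=\frac2n(\xi-\frac23\bar\xi)$, so $\|D_0^{-1}\|\le 4/n$. Hence the equation $D\xi\equiv n/4$ has a solution with all entries $1/6+o(1)$.

Keep each triple $e$ in $U$ independently with probability $\sum_{y\in e}\xi(y)=1/2+o(1)$. With high probability, all degrees are $n/4\pm n^{2/3}$. Since $|R\setminus U|=O(1)$, with high probability we also keep at least $n^{1+\delta}/3$ triples of each nonempty $F_u$. Apply Lemma~\ref{nibble}, with $\Delta:=n/4+n^{2/3}$, to these sets and to the set of all triples kept. $\Box$

\medskip

Let $L:=L_0\cup(U\setminus V(M_1))$. Since $|A|\equiv 2m'\pmod 3$, we have $|L|\equiv 2-2m'\equiv m'-10\pmod 3$. So $m'-10-13(|L|-3)$ is a large positive multiple of $3$, and we can write it as $9i+12i'$ with $i,i'\ge0$.

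Starting from $L$, perform $i$ moves of the first kind, $i'$ of the second, and then $|L|-3$ of the third, always on points that are currently uncovered. Fewer than $m'$ pairs are ever spent, so each move can be made with unspent pairs of $\sigma_0$. At the end, exactly $m'-10$ pairs have been spent, and the uncovered points form a state $u$. If these pairs and any ten pairs of $\sigma$ are deleted from $A$, the rest of $A$ is matchable. Adding $M_0$, $M_1$, and the triples of the moves gives the required matching. \qed

\section{Links and labels}

A {\it switch} is a set $T$ of points, with a subset $N$ of {\it nodes}, such that $T\setminus\{x\}$ is matchable for every $x\in N$. A switch with two nodes $x,x'$ is a {\it link} for $x,x'$. We use two constructions, both immediate from the definition.
\begin{itemize}
\item If $T$ is a link for $y,y'$ and $w,\,w*y,\,w*y'\notin T$, then adding these three points gives a link for $w*y,\,w*y'$. We call $(w*y,w*y')$ the {\it translate} of $(y,y')$ by $w$.
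\item If links for the pairs $x_0,x_i$, $1\le i\le r$, meet only in $x_0$, then their union is a switch with nodes $x_0,\ldots,x_r$.
\end{itemize}
Two points with a link in $U$ have the same label in $G(U)$. This section gives a partial converse. A {\it difference} is a vector $x-x'$, where $x=x'$ is allowed.

\begin{lemma}\label{reduce}
Let $Y$ be small, and let $z=\sum_{i=1}^m(-1)^iu_i$ with $u_i\in V$, $m$ even, and $m=O(1)$. There are points $x,x'$ such that $z-(x-x')$ is a signed sum of $3m$ triples. The points $x,x'$, and all points of these triples other than the $u_i$, lie outside $Y\cup\{u_1,\ldots,u_m\}$. If the $u_i$ are distinct, then the triples of each sign form a matching.
\end{lemma}

\pf Choose independent uniform points $x_0,y_1,\ldots,y_m$. Put $y_{m+i}:=u_i*y_i$ for $i\le m$, and $x_i:=x_{i-1}*y_i$ for $i\le 2m$. Then
$$z-(x_{2m}-x_0)=\sum_{i=1}^m(-1)^i(u_i+y_i+y_{m+i})-\sum_{i=1}^{2m}(-1)^i(x_{i-1}+y_i+x_i).$$
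All new points are uniform, any two of the $y_i$ coincide with probability $1/n$, and each $x_i$ is independent of $(y_1,\ldots,y_m)$. If $0<j-i<2m$, then the interval $(i,j]$ contains exactly one of $l$ and $m+l$ for some $l\le m$. Given $x_i$ and the other variables among $y_1,\ldots,y_m$, the point $x_j$ is a bijective function of $y_l$. So $x_i=x_j$ with probability $1/n$.

Hence, with probability $1-o(1)$, the new points avoid $Y\cup\{u_1,\ldots,u_m\}$ and are distinct, except that $x_0$ may equal $x_{2m}$. Each new point then lies in at most one triple of each sign. \qed

\begin{lemma}\label{group}
Let $W$ be small and let $U:=V\setminus W$.
\begin{itemize}
\item[$(i)$] If $X$ is small, then the natural map $G(U\setminus X)\to G(U)$ is onto.
\item[$(ii)$] $G(U)$ is finite, and every fibre has at most $4n/|G(U)|$ points. In particular, $|G(U)|\le 4n$.
\item[$(iii)$] At most $2|W|+2$ fibres are empty.
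\end{itemize}
\end{lemma}

\pf Let $g\in G(U)$. By repeated use of Lemma~\ref{reduce} with $m=4$, it is represented by a difference $y-y'$. For all but $o(n)$ points $w$, we have
\begin{equation}\label{shift}
w*y,\ w*y'\in U\quad\mbox{and}\quad\phi(w*y')-\phi(w*y)=g.
\end{equation}
Choosing $w$ so that both points avoid $X$ proves $(i)$.

Let $N$ be a fibre of size $r\ge 1$, let $x\in N$, and let $w$ be uniform. By Markov's inequality, with probability $1-o(1)$ at least half of $w*N$ lies in the fibre of $w*x$. So all but $o(n)$ points lie in fibres of size at least $r/2$. By (\ref{shift}), every $g$ is therefore represented by at least $nr/4$ ordered pairs. This proves $(ii)$.

By (\ref{shift}), for each $g$ and all but $o(n)$ points $y\in U$, some $x\in U$ has label $\phi(o*y)-g=c-\phi(y)-g$. If the fibre of $g$ is empty, then $x=y$ or $x*y\in W$. So each empty fibre accounts for at least $n/2$ such ordered pairs, and there are at most $(|W|+1)n$ in all. This proves $(iii)$. \qed

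\begin{lemma}\label{links}
There is an absolute constant $C$ such that, for every small $Y$ and $1\le K\le n^{1/4}$, one of the following holds.
\begin{itemize}
\item[$(i)$] At least $Kn$ ordered pairs of distinct points have a link of size at most $CK$ that avoids $Y$.
\item[$(ii)$] There is a set $T$ of at most $CK$ points such that the following holds for $U:=V\setminus(Y\cup T)$. If $x,x',w\in U$ are distinct and $x-x'\in\Lambda(U)$, then $x,x'$ have a link of size at most $CK$ that avoids $Y\cup\{w\}$.
\end{itemize}
\end{lemma}

\pf Take absolute constants $1\ll C_1\ll C_2\ll C$. For $T\subseteq V\setminus Y$, let $\Gamma(T)$ be the set of pairs $(w*t,w*t')$ such that $t,t'$ have a link $T_0\subseteq T$ and $w,\,w*t,\,w*t'\notin Y\cup T_0$. Each such pair has a link of size at most $|T|+3$ avoiding $Y$.

Start with $T=\emptyset$. Whenever $|\Gamma(T)|$ can be increased by at least $n/4$ by adding at most $C_2$ points outside $Y$ to $T$, do so. If this happens $\lceil 4K\rceil$ times, then $(i)$ holds. So assume that the process stops earlier, and let $U:=V\setminus(Y\cup T)$. From now on, differences are taken in $U$. Call $y-y'$ {\it null} if $y=y'$ or at least $n/2$ translates of $(y,y')$ lie in $\Gamma(T)$.

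\claim{1} Let $y-y'$ be null and nonzero, and let $X\subseteq U\setminus\{y,y'\}$ have bounded size. Then $y,y'$ have a link that avoids $Y\cup X$ and has at most six points outside $T$.

Let $X':=T\cup X\cup\{y,y'\}$. Choose $w_0$ such that $(a,a'):=(w_0*y,w_0*y')$ lies in $\Gamma(T)$, the points $w_0,a,a'$ avoid $Y\cup X'$, and $a*t\notin X'$ for all $t\in T$. This is possible because the last two conditions exclude only $O(|Y|+|X'|^2)=o(n)$ choices. Write $(a,a')=(w*t,w*t')$ as in the definition of $\Gamma(T)$. Then $w=a*t$ lies outside $Y\cup X'$, and $w\ne w_0$ since $t\ne y$. Translate the link for $t,t'$ by $w$ and then by $w_0$. $\Box$

\claim{2} Let $y-y'$ be null and let $x,x'\in U\setminus\{y,y'\}$. Suppose that $(x-x')-(y-y')=V(M)-V(M')$ for matchings $M,M'$ in $U$ of size at most $C_1$. Then $x-x'$ is null.

We may assume $x\ne x'$. If $y=y'$, then $V(M)\cup V(M')$ is a link for $x,x'$. Otherwise $y$ is covered only by $M'$, and $y'$ only by $M$. By Claim 1, there is a link $T_0$ for $y,y'$ that meets $V(M)\cup V(M')$ only in these two points. Extend $M$ by a matching on $T_0\setminus\{y'\}$, and $M'$ by a matching on $T_0\setminus\{y\}$. This again gives a link for $x,x'$.

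In both cases the link avoids $Y$ and has at most $C_2$ points outside $T$. Adding them to $T$ would put all but $o(n)$ translates of $(x,x')$ in $\Gamma(T)$. Since the process has stopped, at least $n/2$ of them are there already. $\Box$

\claim{3} If $y-y'$ is null and $(x-x')-(y-y')$ is a signed sum of at most $72$ triples in $U$, then $x-x'$ is null.

Call a vector {\it simple} if its entries lie in $\{0,1,-1\}$. We first join $y-y'$ to $x-x'$ by a bounded sequence of simple vectors in which each step adds or subtracts a triple in $U$.

Write $x-x'=(y-y')+\sum_j\epsilon_jf_j$, where the $f_j$ are triples. Expand the right side as a list of signed points, omitting $y-y'$ if it is zero. For each term $\epsilon v$, choose a triple $e\ni v$ in $U$ whose other two points are new, and replace the term by $\epsilon v-\epsilon e$. The resulting vector $z^*$ is simple, and adding $\epsilon e$ restores the term.

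To go from $z^*$ to $y-y'$, restore the three terms of $\epsilon_jf_j$ and subtract $\epsilon_jf_j$, for each $j$ in turn. Then restore the remaining terms. To go from $z^*$ to $x-x'$, note that the list consists of the terms of $x-x'$ (if it is nonzero) and some couples $v,-v$. Such a couple contributes $e'-e$ to $z^*$, which we remove by adding $e$ and then subtracting $e'$. Then restore the remaining terms. Every vector on these two routes is simple.

Let $y-y'=z_0,z_1,\ldots,z_l=x-x'$ be the sequence obtained. The coordinate sum of $z_i$ is a multiple of $3$. Make it zero by adding or subtracting disjoint new triples, and apply Lemma~\ref{reduce}. This gives a difference $d_i$ on new points and matchings $M_i,M_i'$ in $U$ with
$$z_i-d_i=V(M_i)-V(M_i').$$
We choose the new points for different $i$ to be distinct, and to avoid $x,x',y,y'$ and the supports of $z_0,\ldots,z_l$.

Suppose $z_i-z_{i+1}=e$; the case $-e$ is symmetric. The entries of $(z_i,z_{i+1})$ agree outside $e$, and are $(1,0)$ or $(0,-1)$ on $e$. Hence $M_i\cup M_{i+1}'$ and $M_i'\cup M_{i+1}\cup\{e\}$ are matchings, and the difference of their point sets is $d_{i+1}-d_i$. By Claim 2, the differences $d_0,\ldots,d_l$ and $x-x'$ are null in turn. $\Box$

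\claim{4} Every difference in $\Lambda(U)$ is null.

Let $z$ be a sum of at most four differences. By Lemma~\ref{reduce}, there is a difference $d$ such that $z-d$ is a signed sum of at most $24$ triples in $U$. We call any such $d$ a {\it reduction} of $z$. Put $\nu(z):=1$ if $d$ is null, and $\nu(z):=0$ otherwise. By Claim 3, $\nu$ is well defined, and $\nu(z)=\nu(z')$ whenever $z-z'$ is a signed sum of at most $24$ triples in $U$.

For a sum $z$ of at most three differences, let $[z]$ be the function $g\mapsto\nu(z+g)$ on differences $g$. Then $[z]=[d]$ for every reduction $d$ of $z$. On the set of these functions, define $[d]+[d']:=[d+d']$ for differences $d,d'$. We have $[d+d'](g)=[d](g')$, where $g'$ is a reduction of $d'+g$. So the sum depends on $d$ only through $[d]$, and likewise for $d'$. Both ways of bracketing $[d]+[d']+[d'']$ give $[d+d'+d'']$. Thus we have an abelian group, with zero $[0]$ and $-[d]=[-d]$.

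The homomorphism from $\mathbb Z_0^U$ that sends each $x-o$ to $[x-o]$ sends every difference $d$ to $[d]$. For triples $e,e'$ in $U$, the vector $e-e'$ is a sum of three differences, so it is sent to $[e-e']=[0]$. Hence every difference $d\in\Lambda(U)$ has $[d]=[0]$, and so $\nu(d)=\nu(0)=1$. $\Box$

\medskip

Now $(ii)$ follows from Claims 1 and 4. \qed

\section{Systems close to an abelian group}

\begin{lemma}\label{close}
If the system is close to an abelian group and has no almost parallel class, then $n=2^s-1$ or $n=2\cdot3^s+1$ for some $s$.
\end{lemma}

\pf Start with $W$ as in the definition of closeness. While $|G(V\setminus W)|$ can be increased by adding at most $n^{0.03}$ points to $W$, do so. By Lemma~\ref{group}, each step at least doubles the order of the group, which never exceeds $4n$. So we end with $|W|\le n^{0.04}$.

Let $U:=V\setminus W$, $G:=G(U)$, and $h:=|G|\ge n^{0.99}$. Every fibre has at most $4n^{0.01}$ points, and
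\begin{equation}\label{stable}
G(U\setminus X)\to G\mbox{ is an isomorphism whenever }|X|\le n^{0.03}.
\end{equation}
Call a triple $\{w,x,y\}$ with $w\in W$ and $x,y\in U$ an {\it outer triple}, and call $c-\phi(x)-\phi(y)$ its {\it label}. Suppose that $z$ is a point and that $M$ is a matching of outer triples which covers $W\setminus\{z\}$ and misses $z$. Extend $\phi$ by giving each point of $W\setminus\{z\}$ the label of its triple. We call $(M,z)$ {\it balanced} if
$$\phi(V\setminus\{z\})=\frac{n-1}{3}\,c.$$
We first show that a balanced pair avoiding one fixed switch yields an almost parallel class (Claim 1). We then show that at most one point of $W$ has many labels (Claim 2), and count the points in each fibre (Claims 3 and 4).

\claim{1} For every point $z_0$, there is a set $T\subseteq U\setminus\{z_0\}$ of size $O(n^{0.02})$ that meets $V(M)\cup\{z\}$ for every balanced $(M,z)$.

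Let $D$ be the set of $(x,y)\in U^2$ with $x*y\in W$ or $x\in\{y,\mu(y),\mu^{-1}(y)\}$. Then $|D|\le(|W|+3)n$. By averaging, there is a nonempty fibre $N=\phi^{-1}(g_0)$, not containing $z_0$, such that only $O(n^{0.05})$ pairs in $D$ have label sum $c-g_0$.

Fix $x_0\in N$. For each other $x\in N$ in turn, we find a link for $x_0,x$. Apply Lemma~\ref{links} with $K:=5n^{0.01}$, where $Y$ consists of $W$, $N$, $z_0$, and the earlier links. Fewer than $Kn$ ordered pairs have equal labels, so conclusion $(ii)$ holds, for a set $U'\subseteq U$ with $|U\setminus U'|=O(n^{0.02})$. Choose $w$ with $w,\,w*x_0,\,w*x\in U'$. The last two points have equal labels, so by (\ref{stable}) their difference lies in $\Lambda(U')$. Hence they have a link of size $O(n^{0.01})$ avoiding $Y\cup\{w\}$, and we translate it by $w$. The union $T$ of $N$ and these links is a switch with node set $N$.

Suppose that $(M,z)$ is balanced and avoids $T$. Let $Z:=V(M)\cup\{z\}\cup T$, so $W\subseteq Z$ and $n-|Z|\equiv2\pmod 3$. By Lemma~\ref{pairs} with $Y=W$, all pairs of $P$ inside $U$ have the same label sum $\kappa$. Call a state $u$ in $U$ {\it suitable} if
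$$\phi(u)+10\kappa=8c-g_0.$$
Consider an extended round on a suitable state. With probability at least $0.99$, its pairs avoid $Z$ and it is proper, except that the pairs of $v_0$ and $v_3$ may meet. In this event, summing over its seven triples gives $\phi(t_0)+\phi(t_3)=c-g_0$. As $t_3$ is uniform, the probability that this holds and $(t_0,t_3)\in D$ is $o(1)$. So, with probability at least $1/2$, the extended round is proper, its pairs avoid $Z$, and $t_0*t_3\in N$.

Colour at random, and let $\sigma$ be the set of red-blue pairs avoiding $Z$. By Lemma~\ref{colour}, we may assume that $|\sigma|\ge 10$ and that every suitable state has such an outcome with all ten pairs in $\sigma$. Let $u$ be given by Lemma~\ref{absorb}, with $R$ and all $F_u$ empty. Since $(M,z)$ is balanced and $\phi(T)=g_0+\frac{|T|-1}{3}c$, summing the labels shows that $u$ is suitable.

Now take the seven triples of the outcome for $u$, the triple $\{t_0,t_3,t_0*t_3\}$, a matching on $T\setminus\{t_0*t_3\}$, the matching from Lemma~\ref{absorb}, and $M$. Together they miss only $z$, a contradiction. $\Box$

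\medskip

Call $w\in W$ {\it wide} if its outer triples have more than $n^{0.1}$ different labels, and {\it narrow} otherwise.

\claim{2} At most one point is wide.

Suppose $w_1$ and $w_2$ are wide. Take $T$ from Claim 1. Greedily cover $W\setminus\{w_1,w_2\}$ by a matching $M'$ of outer triples avoiding $T$, and let $B:=W\cup T\cup V(M')$. Then $|B|=O(n^{0.04})$. So each $w_i$ lies in at least $n^{0.1}/2$ outer triples that have distinct labels and meet $B$ only in $w_i$. Choose one of these, $e_i$, at random for each $i$ independently, and let $\ell_i$ be its label.

For $z\in U$, the balance condition reads $\phi(z)=\ell_1+\ell_2+\lambda$, where $\lambda$ is a constant. Given either triple, this element is uniformly distributed on at least $n^{0.1}/2$ values. By Lemma~\ref{group}$(iii)$, with probability $1-o(1)$ its fibre is nonempty and avoids $B\cup e_1\cup e_2$. Also, $e_1\cap e_2=\emptyset$ with probability $1-o(1)$. This contradicts Claim 1. $\Box$

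\medskip

Denote the wide point by $\infty$. If there is none, then all terms and conditions involving it are omitted below. An outer triple through $w$ is {\it popular} if at least $n^{0.1}$ outer triples through $w$ have its label. Call $x\in U$ {\it typical} if no triple through $x$ has two points in $W$, and every triple through $x$ and a narrow point is popular. At most $|W|^2+2|W|n^{0.2}\le n^{1/4}$ points of $U$ are not typical.

For typical $x$, extend $\phi$ to $\phi_x:V\to G$ by giving each $w\in W$ the label of the triple through $w$ and $x$. Write $a:=\phi(x)$ and $\ell_x:=\phi_x(\infty)$. Every triple through $x$ has $\phi_x$-sum $c$. Hence
\begin{equation}\label{row}
|\phi_x^{-1}(g)\setminus\{x\}|=|\phi_x^{-1}(c-a-g)\setminus\{x\}|\qquad\mbox{for all }g\in G.
\end{equation}

\claim{3} There are an integer $r\ge1$ and a set $E\subseteq G$ of size at most $9n^{1/4}$ such that $|\phi^{-1}(g)|=r$ for all $g\notin E$. Moreover, $E$ contains the labels of all points of $U$ that are not typical and of all outer triples through narrow points.

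Let $E_0$ consist of the labels just mentioned and the elements with empty fibres, so $|E_0|\le 2n^{1/4}$. Every $a\notin E_0$ is the label of a typical point $x$. By (\ref{row}), the fibres of $g$ and $c-a-g$ have the same size unless one of these elements lies in $E_0\cup\{a,\ell_x\}$. So at most $(3|E_0|+4)h\le 7n^{1/4}h$ ordered pairs of fibres have different sizes. Thus all but $7n^{1/4}$ fibres have a common size $r$, which is positive by Lemma~\ref{group}$(iii)$. Add the exceptions to $E_0$. $\Box$

\medskip

Call $x\in U$ {\it generic} if
\begin{itemize}
\item $\phi(x)\notin E\cup(c-E-E)$ (so $x$ is typical),
\item $\phi(x*\infty)\notin E$, and
\item $\ell_x\notin E$ or the triple through $x$ and $\infty$ is popular.
\end{itemize}
All but $O(n^{0.51})$ points are generic, and all but $o(h)$ elements of $G$ are labels of generic points. Let $f_x(g):=|\phi_x^{-1}(g)|-r$, so that $\sum_gf_x(g)=n-rh$.

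\claim{4} Let $x$ be generic, with label $a$.
\begin{itemize}
\item[$(i)$] $f_x(c-2a)=-1$ if $c-2a\in E$, and $f_x(\ell_x)=1$ if $\ell_x\notin E$. All other values of $f_x$ are zero.
\item[$(ii)$] If $c-2a\notin E$ and $3a\ne c$, then $\infty$ exists and $\ell_x=a$.
\end{itemize}

Outside $E$, statement $(i)$ follows from Claim 3. Let $g\in E$ and $g':=c-a-g$. As $x$ is generic, $g\ne a$ and $g'\notin E\cup\{\ell_x\}$. So by (\ref{row}), $f_x(g)$ is $-1$ if $g'=a$ and $0$ otherwise. For $(ii)$, equation (\ref{row}) with $g=a$ gives $f_x(a)-1=f_x(c-2a)\ge0$, and we apply $(i)$. $\Box$

\medskip

By Claim 4$(i)$, we have $n-rh\in\{-1,0,1\}$.

Suppose $n=rh$. Then $h$ is coprime to $6$, so some generic point has $c-2a\notin E$ and $3a\ne c$. For this point, Claim 4 gives $n-rh=1$, a contradiction.

Suppose $n=rh-1$. Then $3\nmid h$. Adding a constant to all labels preserves the balance condition, so we may assume $c=0$. By Claim 4$(i)$, every generic $x$ has $-2a\in E$ and $\ell_x\in E$. The first fact shows that the map $g\mapsto 2g$ has a kernel of size greater than two, so the elements of $G$ sum to zero. Hence $\phi_x(V)=2a$. The second fact shows that all outer triples through $x$ are popular.

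If $r\ge2$, or if $4a\ne0$ for some generic $x$, then there are a generic $x$ and a point $z\in V$ with $\phi_x(z)=2a$. Take $T$ from Claim 1 with $z_0:=z$. By popularity, we can greedily cover each $w\in W\setminus\{z\}$ by an outer triple with label $\phi_x(w)$, so that these triples are disjoint and avoid $T\cup\{z\}$. This gives a balanced pair avoiding $T$, a contradiction. So $r=1$, and $4a=0$ for more than half of all $a\in G$. Thus $4G=0$, and $n=2^s-1$ for some $s$.

Finally, suppose $n=rh+1$. Then $\infty$ exists, and every generic $x$ has $c-2a\notin E$ and $\ell_x\notin E$. Let $\{\infty,x,y\}$ be a triple with $x$ and $y$ generic. If $3\phi(x)\ne c$ and $3\phi(y)\ne c$, then Claim 4$(ii)$ gives $\phi(x)=\ell_x=\ell_y=\phi(y)$, and so $3\phi(x)=c$ after all. Hence at least $(1/2-o(1))n$ points have a label $a$ with $3a=c$. It follows that $G_3:=\{g\in G:3g=0\}$ has index at most two.

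Assume that $n$ is not of the form $2\cdot3^s+1$. Since $rh$ is even, there are two cases.
\begin{itemize}
\item $G=G_3$ and $r\ge4$. Here let $x$ be any generic point. If $\ell_x\ne a$, then $3a=c$ by Claim 4$(ii)$, and (\ref{row}) with $g=\ell_x$ gives $2\ell_x=c-a=2a$. As $h$ is odd, this is impossible. So $\ell_x=a$.
\item $G_3$ has index two and $r\ge2$. Here let $x$ be any generic point with $3a\ne c$. Then $\ell_x=a$, and $x*\infty$ has label $c-2a\ne a$.
\end{itemize}
In both cases, we obtain at least $h/3$ outer triples through $\infty$ with distinct labels, each having fewer than $r$ points in any one fibre. Take $T$ from Claim 1, and cover $W\setminus\{\infty\}$ by a matching $M'$ of outer triples avoiding $T$. If we add a triple through $\infty$ with label $a$, the balance condition reads $\phi(z)=a+\lambda$ for a constant $\lambda$. Choose one of our $h/3$ triples so that $a+\lambda\notin E$, and so that both the triple and the fibre of $a+\lambda$ avoid $T\cup V(M')$. This fibre has $r$ points, and one of them lies outside the triple. Taking it as $z$ contradicts Claim 1. \qed

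\section{Systems not close to an abelian group}

In this section, we find two disjoint switches and use them to finish an almost parallel class. One switch is not enough, because the point to be missed might be forced to lie inside it. We first show that a shortage of switches produces a large group.

\begin{lemma}\label{switch}
Let $Y$ be small and let $K$ be an integer with $1\le K\le n^{0.1}$. Then one of the following holds.
\begin{itemize}
\item[$(i)$] Some switch avoiding $Y$ has at least $K$ nodes and $O(K^2)$ points.
\item[$(ii)$] Some set $T$ of $O(K^2)$ points has $|G(V\setminus(Y\cup T))|\ge n/(30K)$.
\end{itemize}
\end{lemma}

\pf Assume that $(ii)$ fails. For $i=1,\ldots,10K$, we choose a pair $(y_i,y_i')$ and a link $T_i$ for it of size $O(K)$, avoiding $Y$ and the earlier links. We require that at least $n/2$ translates of this pair lie outside the set $\Gamma$ of all translates of earlier pairs.

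At step $i$, apply Lemma~\ref{links} to $Y\cup T_1\cup\cdots\cup T_{i-1}$ with parameter $20K$. If its first conclusion fails, then at most $21Kn$ ordered pairs in the resulting set $U$ have equal labels. The Cauchy--Schwarz inequality then gives $|G(U)|\ge n/(30K)$, contrary to our assumption. So at least $20Kn$ pairs have suitable links. Each translation permutes $V^2$, so at most $2|\Gamma|<20Kn$ pairs have $n/2$ or more translates in $\Gamma$. Hence the choice is possible.

The chosen pairs have at least $5Kn$ distinct translates $(w*y_i,w*y_i')$. Discard the $o(Kn)$ translates for which one of $w,\,w*y_i,\,w*y_i'$ lies in $Y\cup\bigcup_jT_j$. Some point $x_0$ is the first entry of at least $3K$ remaining translates. These have distinct indices $i$ and distinct second entries $x_i$, and the points $w_i:=x_0*y_i$ are distinct. So each set $\{w_i,x_i\}$ meets at most two others, and we can keep $K$ disjoint ones. The corresponding links $T_i\cup\{w_i,x_0,x_i\}$ meet only in $x_0$, and their union satisfies $(i)$. \qed

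\medskip

The second switch will have to avoid a reserved set that is much larger than $n^{0.01}$. The next lemma deals with this by offering four disjoint reserved sets.

\begin{lemma}\label{glue}
Let $V\setminus U$ be small, and let $Y_1,\ldots,Y_4$ be disjoint small sets. If $|G(U\setminus Y_i)|\ge n/K$ for each $i$, then $|G(U)|\ge n/(64K^4)$.
\end{lemma}

\pf Let $U_i:=U\setminus Y_i$ and $U^*:=\bigcap_iU_i$. By Lemma~\ref{group}, the map $G(U^*)\to G(U_i)$ is onto, and its kernel $H_i$ has size at most $4K$. So $Q:=G(U^*)/(H_1+\cdots+H_4)$ has size at least $|G(U_1)|/(4K)^3\ge n/(64K^4)$. We obtain surjections $\psi_i:\mathbb Z_0^{U_i}\to Q$ that vanish on $\Lambda(U_i)$ and agree on $\mathbb Z_0^{U^*}$.

Take $o\in U^*$. For $x\in U\setminus U^*$, choose $w\ne o$ with $w,\,w*o,\,w*x\in U^*$. Then $\psi_i(x-o)=\psi_i(w*o-w*x)$ whenever $x\in U_i$, and the right side does not depend on $i$. So the $\psi_i$ have a common extension $\psi:\mathbb Z_0^U\to Q$.

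Fix a triple $e_0$ in $U^*$. Every triple $e$ in $U$ avoids some $Y_i$, so $\psi(e-e_0)=0$. Hence $\psi$ vanishes on $\Lambda(U)$, and $Q$ is a quotient of $G(U)$. \qed

\begin{lemma}\label{far}
If the system is not close to an abelian group, then it has an almost parallel class.
\end{lemma}

\pf By Lemma~\ref{switch} with $Y=\emptyset$, there is a switch $T$ of size $O(n^{4\delta})$ whose node set $N$ has at least $n^{2\delta}$ points. Call an ordered pair $(a,t)$ of points {\it open} if, for at least half of the nodes $x\in N$, the points
\begin{equation}\label{last}
a,\qquad b:=t*x,\qquad z:=a*b
\end{equation}
are distinct and lie outside $T$.

Let $u$ be a state and let $x'$ be a good point outside $u$. Perform a round on $u$, and put
$$k:=t_2*x',\qquad a:=t_1*\mu(k).$$
We regard $k$ as a tenth key. Both $k$ and $a$ are uniform, since $t_2$ is uniform and $a$ is bijective in $y_1$. Call the outcome {\it usable} if
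\begin{itemize}
\item the ten pairs lie in $P$, are disjoint, and avoid $T\cup u\cup\{x',a\}$, and
\item $(a,t_3)$ is open.
\end{itemize}
Call $(u,x')$ {\it promising} if the outcome is usable with probability at least $1/2$.

\claim{1} For every state $u$, every set $N'$ of at least $n^{5\delta}$ points contains an $x'$ such that $(u,x')$ is promising.

Choose $x'$ at random from the good points of $N'\setminus u$, independently of the round. Given $x'$, the key $k$ is independent of each other key except $v_2$. The pairs of $k$ and $v_2$ meet only if $x'\in\{k,\,k*\mu(k),\,k*\mu^2(k)\}$, which has probability at most $1/1000+1/n$. So, with probability at least $0.98$, the ten pairs lie in $P$, are disjoint, and avoid $T\cup u\cup\{x'\}$.

As $k$ does not depend on $y_1$, we have $a\in\{k,\mu(k)\}$ with probability $O(1/n)$. Given the round, $a$ is an injective function of $x'$, so it lies in one of the other nine pairs with probability $o(1)$.

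Now fix $x\in N$, and define $b,z$ by (\ref{last}) with $t=t_3$. The point $b$ is uniform and does not depend on $x'$. Given the round, both $a$ and $z$ are injective functions of $x'$. Since $|T|=o(|N'|)$, the points $a,b,z$ are distinct and outside $T$ with probability $1-o(1)$. By Markov's inequality, $(a,t_3)$ is open with probability $1-o(1)$. The claim follows by averaging over $x'$. $\Box$

\medskip

Colour at random with four shades each of red, blue, and green. For $1\le i\le4$, let $\sigma_i$ be the set of red-blue pairs of shade $i$ that avoid $T$, and let $R_i$ be the set of green points of shade $i$ outside $T$.

\claim{2} We can choose the colouring so that the following hold for each $i$.
\begin{itemize}
\item[$(i)$] Every promising $(u,x')$ has $n^{1-27\beta}$ usable outcomes whose ten pairs lie in $\sigma_i$ and whose points $a$ are distinct and lie in $R_i$.
\item[$(ii)$] For every open $(a,t)$, at least $n^{2\delta-3\beta}$ nodes $x\in N$ give distinct points $a,b,z$ in (\ref{last}) with $b,z\in R_i$.
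\end{itemize}

By Lemma~\ref{colour} and a union bound, $(i)$ holds with probability $1-o(1)$. For an open $(a,t)$, both $b$ and $z$ are injective functions of $x$. So, among the nodes that witness openness, at least $|N|/6$ give disjoint sets $\{b,z\}$. Each of these sets lies in $R_i$ with probability $n^{-2\beta}$, independently. By Chernoff's bound and a union bound, $(ii)$ holds with probability $1-o(1)$. $\Box$

\claim{3} For some $i$, there is a switch $T'$ of size $O(n^{10\delta})$, with a set $N'$ of at least $n^{5\delta}$ nodes, that avoids $T\cup R_i\cup V(\sigma_i)$.

The sets $Y_i:=R_i\cup V(\sigma_i)$ are small and disjoint. If the claim fails, then Lemma~\ref{switch} gives sets $T_i$ of size $O(n^{10\delta})$ with
$$|G(V\setminus(T\cup Y_i\cup T_i))|=\Omega(n^{1-5\delta}).$$
Let $W:=T\cup T_1\cup\cdots\cup T_4$. By Lemma~\ref{group}$(i)$ and Lemma~\ref{glue}, we have $|G(V\setminus W)|=\Omega(n^{1-20\delta})$. So the system is close to an abelian group, a contradiction. $\Box$

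\medskip

Fix this $i$. For each state $u$, use Claim 1 to choose $x'\in N'$ with $(u,x')$ promising. Let $F_u$ be the set of triples $\{a,b,z\}\subseteq R_i$ arising from the outcomes in Claim 2$(i)$ and the nodes in Claim 2$(ii)$, with $t=t_3$. Different choices give different ordered pairs $(a,b)$, so
$$|F_u|\ge n^{1+2\delta-30\beta}/6\ge n^{1+\delta}.$$
Since $|T|\equiv|T'|\equiv1\pmod 3$, we may apply Lemma~\ref{absorb} with $Z:=T\cup T'$, $R:=R_i$, and $\sigma:=\sigma_i$. We obtain a state $u$ and a triple $\{a,b,z\}\in F_u$. Consider the outcome and the nodes $x\in N$ and $x'\in N'$ that gave rise to this triple. There is a matching, containing $\{a,b,z\}$, that covers exactly the points outside $T\cup T'\cup u$ and the ten pairs of this outcome.

Delete $\{a,b,z\}$ from that matching. Add the six triples of the round, the triples
$$\{t_2,x',k\},\qquad\{t_1,\mu(k),a\},\qquad\{t_3,x,b\},$$
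and matchings on $T\setminus\{x\}$ and $T'\setminus\{x'\}$. The result is a matching that misses only $z$. \qed

\section{Conclusion}

\noindent{\bf Proof of Theorem~\ref{main}.} If $(i)$ or $(ii)$ holds, then one of the two constructions in Section 1 gives a Steiner triple system of order $n$ with no almost parallel class.

Conversely, consider a Steiner triple system of order $n$ with no almost parallel class. By Lemma~\ref{far}, it is close to an abelian group. Lemma~\ref{close} then gives $(i)$ or $(ii)$. \qed

\end{document}
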